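# Takens' last problem on an open set

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension at least 5 we construct a $C^r$-open set of diffeomorphisms, *each* of which has a wandering domain with non-convergent time averages, and infinitely many sinks. There is an analogous open set of vector fields in dimension at least 6. Earlier answers to Takens' last problem give only dense subsets of open sets.

## 1. Introduction

An orbit is *historic* if the time averages of some continuous function along it do not converge. Takens [T] asked whether there are persistent classes of smooth systems for which historic orbits fill a set of positive Lebesgue measure.

**Previous results.** Building on Colli and Vargas [CV], Kiriki and Soma [KS] proved that historic wandering domains occur densely in Newhouse domains of $C^r$ surface diffeomorphisms, $2\le r<\infty$. Labouriau and Rodrigues [LR] obtained a version for flows: a dense subset of a $C^2$-open set of three-dimensional vector fields, near a heteroclinic network, with open sets of historic orbits. Berger and Biebler [BB] treated $r=\infty,\omega$ and five-parameter families. Barrientos [Ba] treated higher dimensions and $r=1$. For recent refinements see [KNS, ST, Y] and the survey [Be2].

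In all these results historic behaviour is created by a suitable perturbation, so it is obtained on a dense set. The known persistent examples rely on extra structure, such as symmetry, an invariant boundary or neutral fixed points (see [LR, CL]). To my knowledge, no open or even locally residual set of unconstrained smooth systems was known to have the property. Infinitely many sinks were known on locally residual sets [N] and in locally generic families [Be1], but not on an open set.

We replace "dense" by "open".

**Theorem A.** *There is an integer $r$ with the following property. Let $M$ be a closed manifold of dimension $m\ge5$. There are an open set $\mathcal U\subset\mathrm{Diff}^r(M)$ containing $C^\infty$ diffeomorphisms, a nonempty connected open set $\Omega\subset M$ and a continuous function $H$ such that for **every** $f\in\mathcal U$:*

1. *every $x\in\Omega$ satisfies*
$$\liminf_{n\to\infty}\frac1n\sum_{i<n}H(f^ix)\le-\frac14,\qquad \limsup_{n\to\infty}\frac1n\sum_{i<n}H(f^ix)\ge\frac12;$$
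2. *the sets $f^n(\Omega)$ are pairwise disjoint, and their diameters tend to $0$ as $n\to+\infty$;*
3. *$f$ has infinitely many hyperbolic periodic sinks.*

**Theorem B.** *Every closed manifold of dimension at least $6$ carries a nonempty $C^r$-open set of vector fields, each of which has a nonempty open set of historic points and infinitely many attracting periodic orbits.*

Both statements pass to the $C^s$ topology for $r\le s\le\infty$. Palis [P] conjectured that a dense set of systems has finitely many attractors, with physical measures whose basins cover almost every point. In these dimensions and topologies, both parts of that conjecture therefore fail.

The price is dimension and regularity. The integer $r$ is absolute but large, and we claim nothing about three-dimensional flows or the $C^2$ topology.

**Idea of the proof.** We build a piecewise polynomial map $U$ that runs a program. The program simulates $U$ itself at a small scale, in such a way that the effect of any perturbation cancels to first order. A map $\epsilon$-close to $U$ then has a renormalization that is about $\epsilon^{3/2}$-close to $U$, so it is infinitely renormalizable.

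Cancellation requires every instruction to be executed several times at almost the same point. We arrange this with two counters, each hidden at a small scale while the other is read.

Fault-tolerant self-simulation is an idea of Gács [G]. Cancelling systematic errors by repetition is the idea of dynamical decoupling [KL]. We encode Turing machines as Moore does [Mo], and compute with occupied registers as Ben-Or and Cleve do [BC].

Fix a large integer $E$, specified in §5, and put $D=2E$ and $r=D+1$.

## 2. Polynomial words

Let $x_0,\dots,x_3$ be the coordinates of $\mathbb R^4$, with basis $e_0,\dots,e_3$. We write $x_i\mathrel{+}=P$ for the map that adds $P$ to $x_i$. A *gate* is one of the following maps, with $c\in\mathbb Q\setminus\{0\}$:

- a scaling $x_i\mapsto cx_i$;
- a transposition of two coordinates;
- a shear $x_i\mathrel{+}=cP$, where $P$ is a monomial of degree $0$, $1$ or $2$ in the other coordinates;
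- a fold $x_i\mapsto x_i^2$.

Each gate involves at most three coordinates. Folds and shears of degree 1 or 2 are called *special*. If $P,Q$ do not depend on $x_i,x_l$, then
$$x_l\mathrel{+}=P;\quad x_i\mathrel{+}=Qx_l;\quad x_l\mathrel{-}=P;\quad x_i\mathrel{-}=Qx_l\qquad\text{amounts to}\qquad x_i\mathrel{+}=PQ.\tag{1}$$

**Lemma 1.** *Let $y_1,\dots,y_s\in\mathbb Q^4\setminus\{0\}$ be distinct. Let $g_i$ be a rational $n$-jet at $y_i$ with invertible derivative and nonzero value. Then some composition of special gates has the jet $g_i$ at $y_i$ for every $i$. The values $g_i(y_i)$ need not be distinct.*

*Proof. Distinct values and Jacobian one* (compare [F]). Linear shears generate $SL_4(\mathbb Q)$. By (1) and induction on the degree, special shears generate every rational map
$$x\mapsto x+\varphi(\ell(x))e,$$
where $\ell$ is a linear form, $\ell(e)=0$, and $\varphi$ is a polynomial with $\varphi(0)=0$.

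Suppose $\ell$ separates $0,y_1,\dots,y_s$. By Hermite interpolation, such a map can have the jet $x+c\,\ell(x-y_i)^ke$ at $y_i$ and the identity jet at the other points.

With $k=0$, passing through generic intermediate positions, we move the points to their targets. With $k=1$ we obtain all derivatives in $SL_4(\mathbb Q)$. For $k\ge2$, the fields $\ell^ke$ with $\ell(e)=0$ span the divergence-free homogeneous fields of degree $k$ [A]. By Zariski density, rational pairs with separating $\ell$ suffice. We can therefore correct the jets degree by degree.

*Distinct values.* A function $u_i$ with $u_i(y_i)\ne0$ and $du_i(y_i)\neq0$ is the first component of a jet with Jacobian one. The values of the other components can be chosen distinct for distinct $i$. Following these jets by a fold gives the Jacobians $2u_i$. Every nonvanishing jet of a function is a product of two functions of this form. So two such steps produce the required Jacobians, and the first case does the rest.

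*General case.* By shears, send all the values into $\{x_0=1\}$. Factor the resulting jets through the fold of $x_0$, choosing the signs of the square roots so that the number of distinct values increases. Then use induction. ∎

An *alphabet with errors* is a set of letters $a$, each with a gate $g_a$, such that every gate occurs. Each letter also has an *error* $k_a^\lambda\in\mathbb Q[x]^4$. It depends linearly, with finite rank, on a parameter $\lambda$ in a $\mathbb Q$-vector space $\Lambda$. For a word $\mathbf w=a_1\cdots a_n$, define $g_{\mathbf w}$ and $k_{\mathbf w}$ by
$$(g_{a_n}+sk_{a_n})\circ\dots\circ(g_{a_1}+sk_{a_1})=g_{\mathbf w}+sk_{\mathbf w}+O(s^2).$$

A word $\mathbf z$ is *closed* if $g_{\mathbf z}$ has the same $(D+1)$-jet at $0$ as the identity. Let $V$ be the space of rational $D$-jets of vector fields at $0$. For closed $\mathbf z$, let $e_{\mathbf z}:\Lambda\to V$ be the jet of $k_{\mathbf z}$. Then $e_{\mathbf z\mathbf z'}=e_{\mathbf z}+e_{\mathbf z'}$.

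For a polynomial field $\psi$, put $\delta_g\psi=\psi\circ g-Dg\cdot\psi$. We call $\lambda$ a *coboundary* on a set of letters if one $\psi$ satisfies $k_a^\lambda=\delta_{g_a}\psi$ for all of them. In that case $k_{\mathbf w}^\lambda=\delta_{g_{\mathbf w}}\psi$ for words in these letters. Coboundaries are the errors caused by a change of coordinates.

**Lemma 2.** *The maps $e_{\mathbf z}$ form a group. For every finite set of letters $\mathcal A_0$, this group contains every linear map $\Lambda\to V$ that vanishes on the coboundaries on $\mathcal A_0$.*

*Proof.* For a ring $R\subset\mathbb Q$, let $J(R)$ be the group of $(D+1)$-jets that fix $0$, have coefficients in $R$, and have derivative in $GL_4(R)$. It acts on $V$ by $g^*X=(Dg)^{-1}X\circ g$. By Lemma 1, conjugated by a translation, every element of $J(\mathbb Q)$ is the jet of a word.

*Step 1: a finite alphabet.* Add to $\mathcal A_0$ the letters of words with jets $\mathrm{id}\pm X$, for all monomial fields $X$ of degrees $2,\dots,D+1$. Choose an even $n$ such that $R=\mathbb Z[1/n]$ contains all coefficients of these gates and all their scaling factors are units of $R$.

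Add finitely many gates that generate $GL_4(R)$ as a monoid. Add the translations by $\pm e_i/q$, where $q$ is a common denominator of the translations already present. Call the resulting set $\mathcal A$, and put $\Gamma=q^{-1}\mathbb Z^4$.

Conjugation by a power of $n\cdot\mathrm{id}$ divides $X$ by an arbitrarily high power of $n$. By induction on the degree, every element of $J(R)$ is therefore the jet of a word in $\mathcal A$. Steps 2 and 3 use only words in $\mathcal A$.

*Step 2: rigidity.* Let $\Lambda_0$ be the set of $\lambda$ with $k^\lambda_{\mathbf z}(0)=0$ for all closed $\mathbf z$. We show that every $\lambda\in\Lambda_0$ is a coboundary on $\mathcal A$.

Two words with the same jet $y+g$, where $y\in\Gamma$ and $g\in J(R)$, have the same $k(0)$. To see this, append to both a word for the inverse jet.

In particular we may define $\psi(y)=k_{\mathbf w}(0)$, where $\mathbf w$ is any word for the translation by $y\in\Gamma$. The first differences of $\psi$ are the errors of the translation letters. They are polynomials, so $\psi$ is a polynomial. Subtract $\delta\psi$ from all errors. The translation letters now have no error.

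For $g\in J(R)$, put $c(g)=k_{\mathbf w}(0)$, where $\mathbf w$ has jet $g$. Then
$$c(gh)=c(g)+Dg(0)c(h).$$
Subtracting the coboundary of a constant field, we may assume $c(h)=0$ for $h=2\,\mathrm{id}$. Then $c(hgh^{-1})=2c(g)$, so $c$ vanishes on linear maps.

Next let $g=\mathrm{id}+O(|x|^k)$ with $k\ge2$. Assume by descending induction that $c$ vanishes on jets of the form $\mathrm{id}+O(|x|^{k+1})$. The jet $(hgh^{-1})^{2^{k-1}}$ agrees with $g$ to order $k$. Hence $2^kc(g)=c(g)$, and $c(g)=0$. Thus $c\equiv0$.

Let $a\in\mathcal A$, and let the coordinates of $y$ be large powers of $n$. Then $g_a(y)\in\Gamma$, and the jet of $x\mapsto g_a(y+x)-g_a(y)$ lies in $J(R)$. The value of $c$ on this jet is $k_a(y)$. So $k_a$ vanishes on a Zariski dense set, and $k_a=0$.

*Step 3: positivity.* Let $\mathcal L$ be the finite-dimensional space of linear maps $\Lambda\to V$ that vanish on $\Lambda_0$. By Step 2, every $e_{\mathbf z}$ lies in $\mathcal L$. Let $\mathcal C\subset\mathcal L\otimes\mathbb R$ be the closed convex cone they generate.

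If $\mathbf u,\bar{\mathbf u}$ have jets $g,g^{-1}\in J(R)$, then
$$e_{\mathbf u\mathbf z^k\bar{\mathbf u}}=e_{\mathbf u\bar{\mathbf u}}+k\,g^*e_{\mathbf z}.\tag{2}$$
Letting $k\to\infty$ shows that $\mathcal C$ is $J(R)$-invariant. For $g=\pm2^{-k}\mathrm{id}$, the maps $2^{-k}g^*e_{\mathbf z}$ converge to the constant fields $\pm e_{\mathbf z}(0)$. So the invariant subspace $\mathcal C\cap-\mathcal C$ contains $e_{\mathbf z}(0)$. By sign changes of coordinates, it contains each $e_{\mathbf z}(0)_i\,e_i$.

The $J(R)$-orbit of $e_i$ spans $V$. Indeed, it contains all the $e_l$, and $g=\mathrm{id}+x^\alpha x_0e_l$ with $|\alpha|\ge1$ gives
$$g^*e_0=e_0-(\alpha_0+1)x^\alpha e_l+\text{higher terms}.$$
The functionals $e_{\mathbf z}(0)_i$ span the annihilator of $\Lambda_0$. Hence $\mathcal C=\mathcal L\otimes\mathbb R$.

A dense convex cone in a finite-dimensional space is the whole space. Since the $e_{\mathbf z}$ are rational, every element of $\mathcal L$ has a positive integer multiple of the form $e_{\mathbf z}$.

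*Step 4: division.* If $-ke_{\mathbf z}=e_{\mathbf z'}$, then $-e_{\mathbf z}=e_{\mathbf z^{k-1}\mathbf z'}$. As $\mathcal A_0$ was arbitrary, the errors of all closed words form a group. By (2), it is invariant under $J(\mathbb Q)$.

A map as in the statement lies in $\mathcal L$, by Step 2. Write it as $\sum\ell_\alpha X_\alpha$, where $(X_\alpha)$ is a basis of $V$ with $X_\alpha(0)\ne0$. The group contains $k\ell_\alpha e_0$ for some $k\ge1$. The formal flow-box theorem gives $g\in J(\mathbb Q)$ with $g^*(ke_0)=X_\alpha$. So the group contains $\ell_\alpha X_\alpha$. ∎

In a *tagged word*, each occurrence of a letter carries an integer $t\ge0$ and has the error $k_a^{\lambda(t)}$. Here $t\mapsto\lambda(t)$ is an arbitrary polynomial of degree at most $D$.

**Lemma 3.** *Let $\mathbf w$ be a tagged word. Suppose that, without its tags, it is an initial segment of a closed word $\mathbf z$ with $e_{\mathbf z}=0$. Then some $\mathbf z^n\mathbf w$ can be given distinct, arbitrarily large tags so that its error has the same $D$-jet as that of $\mathbf w$, for every $\lambda(\cdot)$.*

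*Proof.* Write $A\equiv B$ if two multisets of integers have the same power sums in degrees $0,\dots,D$. Prouhet's theorem [W] splits $\{0,\dots,k^{D+1}-1\}$ into $k$ equivalent classes. By an affine change, any given integer lies in one of $k$ disjoint equivalent sets whose other elements are arbitrarily large. Below, all newly chosen integers exceed those used before.

Consider the $D$-jet of $(Dg)^{-1}k$ for the whole word. The $l$-th letter of $\mathbf w$, or of any copy of $\mathbf z$, contributes $F_l(\lambda(t))$, where $t$ is its tag. The linear map $F_l$ does not depend on the copy, and $\sum_lF_l=e_{\mathbf z}=0$.

Let $t$ be the tag of the $i$-th letter of $\mathbf w$, and choose $A\equiv\{t\}\cup B$. For each $b\in B$, choose disjoint equivalent sets $Y_b^l$, $1\le l\le|\mathbf z|$, with $b\in Y_b^i$. Put $Y^l=\bigcup_bY_b^l$.

Prepend $|Y^i|$ copies of $\mathbf z$. For $l\ne i$, tag their $l$-th letters by $Y^l$. Tag their $i$-th letters, together with the $i$-th letter of $\mathbf w$, by
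$$A\cup(Y^i\setminus B)\equiv\{t\}\cup Y^i.$$
The total changes by $\sum_{y\in Y^i}\sum_lF_l(\lambda(y))=0$. Do this for each $i$. ∎

## 3. Correcting words

A *tagged error* is a real polynomial map $k(t,x)$ of degree at most $D$ in $t$ and at most $5D$ in $x$. The identities of §2 extend to real errors by linearity. A tagged word $\mathbf w$ *realizes* $(g,k)$ if $g_{\mathbf w}$ and $k_{\mathbf w}$ have the same $D$-jets at $0$ as $g$ and $k$.

The *basic* gates are the scalings by $2^{\pm1}$, the folds, and the special shears with $c=\pm1$.

The *free* gates are the translations and the gates not involving $x_3$. They commute with translations along $e_3$. Let $S$ be the transposition of $x_1$ and $x_3$. Every other gate is conjugate to a free gate by a transposition $(i\,3)$. So we may fix an *expansion* of each gate as a word in $S$ and free gates, with at most one nonlinear letter. Free gates and $S$ are their own expansions.

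**Proposition 4.** *There are tagged words with the following properties. They do not depend on the errors, and within each word the letters that carry errors have distinct positive tags.*

**(a)** *Let the free gates have no error. Let two letters $S,S'$ with gate $S$, and two letters $L,L'$ with gate $\mathrm{id}$, have arbitrary tagged errors. Put $\gamma=k_S(0,0)_3$ and $\gamma'=k_{S'}(0,0)_3$.*

- *A **swap word**, in $S$ and free gates, realizes $(S,\gamma(e_3-e_1))$.*
- *The **link word** realizes $(\mathrm{id},(\gamma'-\gamma)e_3)$. In it, $L$ and $L'$ alternate, starting with $L$, and the last letter is $L$. The letter $S'$ occurs only between an $L$ and the following $L'$, and $S$ occurs only elsewhere.*

*We may take two swap words and a link word with pairwise disjoint tags.*

**(b)** *Let every gate $g$ have an arbitrary tagged error $k_g$. There is a polynomial field $\phi$, depending linearly on finitely many of the $k_g(0,\cdot)$, such that each basic gate $g$ has a word, its **block**, that realizes $(g,\delta_g\phi)$.*

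**(c)** *Let the gates have no error, and let one further letter $P$, with gate $\mathrm{id}$, have an arbitrary tagged error. The **probe word** contains $P$ and realizes $(\mathrm{id},0)$.*

*Proof.* (a) First take all tags to be $0$, and regard the expansion of each gate as one letter.

Suppose the errors equal $\delta\psi$ on the unit translations, on the doublings of $x_0,x_1,x_2$, and on $S$. Then $\psi=ce_3$ for a constant $c$, and $k_S=c(e_3-e_1)$. So $c=\gamma$. Lemma 2 now gives a closed word $\mathbf z$ whose error is the jet of $S(\gamma(e_3-e_1)-k_S)$. The word $\mathbf zS$ has the required error.

For the link, add the letters $Lg'L'$, where $g'$ is the expansion of $g$ with $S'$ in place of $S$. Such a letter has the error $Dg\cdot k_L+k_{g'}+k_{L'}\circ g$. Suppose the errors equal $\delta\psi$ also on these letters, for $g=\mathrm{id}$ and for the gates just listed. As before, $\psi=\gamma e_3$. Then:

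- the identity gives $k_{L'}=-k_L$;
- the translations and doublings give $k_L=c'e_3$ for a constant $c'$;
- the gate $S$ gives $\gamma'=\gamma+c'$.

So Lemma 2 gives a closed word $\mathbf z$ whose error is the jet of $(\gamma'-\gamma)e_3-k_L$. The word $\mathbf zL$ has the required error.

By the group property, the closed words $\mathbf zSS$ and $\mathbf zLL'$ extend, in their respective alphabets, to closed words with zero error. Expand all letters and apply Lemma 3.

(b) Use two letters for each gate, with tags $0$ and $1$. Let $\mathcal A_0$ consist of the basic gates and unit translations, with both tags. The map $\psi\mapsto(\delta_g\psi)_g$, with $g$ ranging over these gates, is injective. So we can choose $\phi$, linear in their errors $k_g(0,\cdot)$, such that $\phi=\psi$ whenever those errors equal $\delta\psi$.

For a basic gate $g$, the polynomial $\Delta=\delta_g\phi-k_g(1,\cdot)$ vanishes on coboundaries on $\mathcal A_0$. Write
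$$\Delta=Dg\cdot\ell+\ell'\circ g,$$
with polynomial fields $\ell,\ell'$ depending linearly on $\Delta$. For invertible $g$, take $\ell'=0$. For the fold of $x_i$, take $\ell'=(\Delta_i|_{x_i=0})e_i$; the $i$-th component of $\Delta-\ell'\circ g$ is then divisible by $x_i$.

Lemma 2 gives closed words $\mathbf z,\mathbf z'$ whose errors are the jets of $\ell,\ell'$. The word $\mathbf z g\mathbf z'$, with the middle letter tagged $1$, realizes $(g,\delta_g\phi)$. Apply the group property and Lemma 3 to $\mathbf z$ and to $\mathbf z'$.

(c) By the group property, some closed word beginning with $P$ has zero error. Tag it by zeros and apply Lemma 3. ∎

Fix these finitely many words. Let $K\ge4$ bound their tags, and fix a negative power of two $\beta$ with $2K\beta<1/8$.

## 4. The machine

### 4.1. Machines as maps

The *states* are finitely many positive integers $j$, with disjoint cells $Q_j=je_0+[-\frac14,\frac14]^4$. The machine is a map
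$$U(je_0+Z)=j'e_0+g_j(Z)\quad\text{on }Q_j.$$
Here $j'$ depends on $j$, and $g_j$ is a fold or a composition of invertible gates. During the computations, the four *registers* $Z_i$ satisfy $|Z_i|\le2K\beta$.

To *push* a digit $d\in\{0,\dots,K\}$, apply $Z_i\mapsto\beta(d+Z_i)$. To *pop* it, exchange $Z_i$ with $Z_0$ and divide $Z_0$ by $\beta$. The point lands in $Q_{j'+d}$, where the registers are exchanged back. The state now records $d$.

Two stacks with bottom markers simulate the tape of a Turing machine. What would remain in the registers after popping all tape symbols is the *data* $x\in\mathbb R^4$. For a given state and tape, $Z$ is an affine function of $x$. Its linear part permutes the coordinates and multiplies them by powers of $\beta$.

To apply a gate to the data, or to push or pop a digit of a data coordinate, the machine moves both stacks to a register that is not involved, acts, and moves them back. Hence any Turing program that uses finitely many gates on the data defines such a map $U$.

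### 4.2. The input

Let $P$ occur $n$ times in the probe word. The input $I$ contains:

- an integer $N$, in binary; we put $\eta=2^{-N}$;
- words $\mathbf u_0,\dots,\mathbf u_n$ in the basic gates, each described by a list of successive concatenations starting from letters;
- an integer $s$ and the number of the start state, in unary.

In $\mathbf u_0P\mathbf u_1\cdots P\mathbf u_n$, replace each basic gate by its block. Assign to each resulting letter an integer $p$, its *node*, as follows. The letters $P$ get their tags in the probe word. The letter with tag $t$ in the $i$-th block gets $tq_i$, where
$$q_i=1+\sum_{l\ge1}i_l\beta^{-l}\qquad\text{for } i=\sum_{l\ge1}i_l2^{l-1}\ge1,\quad i_l\in\{0,1\}.$$

The nodes are distinct, and their digits in base $1/\beta$ are at most $K$. We take $s$ to be the largest number of digits. Order the nodes cyclically along the word, starting from $p_0$. The letter $a(p)$ at $p$, and the successor and predecessor of $p$, are computable in time polynomial in $|I|$.

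### 4.3. The program

The data will have the form
$$x=\eta(te_2+pe_3)+\eta^2\xi,\qquad \eta|\xi|\ll1,\tag{3}$$
where $t$ is a tag from Proposition 4(a) and $p$ is a node. While $t$ or $p$ is on the tape, its term is omitted from (3). Multiplications by powers of two are done by loops. The program has three routines.

**Reading and writing.** To read $p$, multiply $x_3$ by $\beta^s/\eta$, pop $s$ digits onto the tape, and multiply $x_3$ by $\eta$. Writing reverses this and erases $p$ from the tape. The tag $t$ is treated likewise, with one digit.

**A free gate at scale $\rho$,** where $\rho$ is a negative power of two. This is the map $x\mapsto\rho g(x/\rho)$.

- A linear gate is applied directly.
- For a fold of $x_i$, apply it and divide $x_i$ by $\rho$.
- For a quadratic shear of $x_i$, multiply $x_i$ by $\rho$, apply the shear, and divide $x_i$ by $\rho$.
- For a translation $x_i\mathrel{+}=c\rho$, use (1) with $l\notin\{i,3\}$ and with factors $\beta$ and $Q=c\rho/\beta$. To add $\pm Qx_l$, multiply $x_l$ by $\rho$, add $\pm(c/\beta)x_l$, and divide $x_l$ by $\rho$.

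**The probe.** Multiply $x_1$ by $\eta^{-4}$, pop a digit $d\in\{0,1,2\}$, push it back, and multiply $x_1$ by $\eta^4$. If $d\ne1$, count to $2^{|I|^2}$, using one of two copies of the same loop. The states of that copy have the *mark* $\chi=d-1$. Then forget $d$.

There are three kinds of *call*.

- $S$: read $p$, exchange $x_1$ and $x_3$, and write $p$.
- $L$: read $p$ and write its successor.
- $L'$: read $p$ and write its predecessor.

The tape stores the letter $a(p)$ of the current node, and $L,L'$ update it.

At node $p$, the machine performs a *turn* in two parts.

1. If $a(p)=P$, it runs the probe. Otherwise it runs through the expansion of $a(p)$. Free gates are applied at scale $\eta^3$. The at most two occurrences of $S$ are replaced by the two swap words.
2. It runs the link word.

Within swap words and the link word, free gates are applied at scale $\eta^2$ and the other letters are calls. The letter $S'$ is the call $S$, made while the current node is the successor of $p$.

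Before each call, the machine writes the tag $t$ of that call. It clears everything from its memory except $I$, $a(p)$ and the kind of call. After the call it reads $t$. Together with the stored letter, this tells it where to resume.

A turn ends with a call $L$ having a fixed tag $t_0$. The next turn begins by reading $t_0$. All routines performed outside calls are *control operations*. The design ensures the following property.

> $(*)$ The sequence of states and tapes during a call does not depend on $t$. During a control operation, it depends on the current node $p$ only through $a(p)$.

We add two more features.

**The start routine.** Let $X^*$ encode the start state, the tape $I$ and the data $0$. From the start state, the machine passes through four idle states with marks $+1,-1,-1,-1$; the start state is the first of these. It then applies
$$x\mapsto\eta^5x+\eta^4X^*+\eta(t_0e_2+p_0e_3),\tag{4}$$
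stores $a(p_0)$, and begins the turn at $p_0$. The binary digits of $X^*$ are computed from $I$ and added one at a time.

**A sink.** One further state $j_*$ has $U(j_*e_0+Z)=j_*e_0+Z/2$.

All states not marked above have $\chi=0$. Adding a constant to all state numbers, we may assume $U(Q_j)\subset\{X_0\ge1\}$ for all $j$.

The map $U$ is now fixed. It does not depend on $N$ or on the input.

## 5. Cancellation of perturbations

Put $\epsilon=\eta^E$, so that $\eta^D=\epsilon^2$. Let
$$\hat Q_j=Q_j\times[-1,1]^{m-4},\qquad \hat Q=\bigcup_j\hat Q_j,\qquad\hat U(X,z)=(U(X),0).$$
Let $\mathcal F$ be the set of $C^r$ maps $f:\hat Q\to\mathbb R^m$ with $\|f-\hat U\|_{C^r}<\epsilon$. We use inputs of length $(\log N)^{O(1)}$, and take $N$ large.

Fix a state $j$. We follow a family of $f$-orbits parametrized by $\hat Q_j$. Thus **all variables below are functions on $\hat Q_j$, and $\|\cdot\|$ is the $C^r$ norm**, normalized to be submultiplicative.

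Uniformly in $f$ and along the computation, we call a quantity:

- *moderate* if it is at most $2^{(\log N)^{O(1)}}$, where the constants may depend on $E$, $m$ and $U$;
- *tame* if it is at most $\eta^{-C}$ for large $N$, where $C$ is **absolute**, and in particular independent of $E$;
- *small* if it is at most $\epsilon$ times a tame quantity;
- *negligible* if it is at most $\epsilon^{3/2}$ times a tame quantity.

We write $A\simeq B$ if $A-B$ is negligible. Fixed powers of moderate quantities are moderate, and moderate quantities are tame. The nodes, the running times and the distortion of the tape encoding are all moderate.

The next lemma will be applied in a hierarchy whose depth is an absolute constant. Word lengths, degrees and $r$ enter only through moderate factors, because polynomials are evaluated only at arguments of moderate norm. So only finitely many exponents $C$ occur, and none depends on $E$. **We fix $E$ so large that all small quantities below are $o(\eta)$ and all negligible ones are $o(\epsilon)$.**

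**Lemma 5.** *Let $n$ be moderate. Let $g_i,k_i$ be polynomial maps of degree bounded independently of $N$, with moderate and small coefficients respectively. Suppose that $G_{i+1}=g_i(G_i)$ is an orbit of moderate norm, and that all the products*
$$\Phi_{i,l}=Dg_{l-1}(G_{l-1})\cdots Dg_i(G_i)$$
*are tame. Suppose that $Y_0\simeq G_0$, and that $Y_{i+1}\simeq g_i(Y_i)+k_i(Y_i)$ as long as $\|Y_i-G_i\|\le\eta$. Then all $Y_i-G_i$ are small, and*
$$Y_n\simeq G_n+\sum_{i<n}\Phi_{i+1,n}k_i(G_i).$$

*Proof.* Put $\Delta_i=Y_i-G_i$. Then
$$\Delta_l=\Phi_{0,l}\Delta_0+\sum_{i<l}\Phi_{i+1,l}\bigl(k_i(G_i)+\rho_i\bigr).$$
The remainder $\rho_i$ is bounded by a negligible term, plus a moderate multiple of $\|\Delta_i\|^2$, plus a small multiple of $\|\Delta_i\|$.

Let $b\ge\epsilon$ be a small bound for all the sums of the terms containing $k_i$. If $\|\Delta_i\|\le2b$ for $i<l$, the remaining terms are negligible, so $\|\Delta_l\|\le2b$. Induction proves both claims. ∎

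Give each call or control operation a variable $v$. For gates at scale $\eta^3$, put $v=\xi/\eta$. For the probe, define $v$ by
$$\xi=\eta^2(o_j+\eta v),\qquad o_j=je_0+\beta(\chi(j)+1)e_1.$$
In all other cases put $v=\xi$. The unperturbed operation acts on $v$ as a gate $g$, possibly the identity. Let $h=t$ for a call and $h=p$ for a control operation.

**Lemma 6.** *Suppose that $v$ is moderate and $\|z\|=O(\epsilon^{1/2})$ at the start of the operation. Then $f$ follows the same states as $U$, we have $\|z\|=O(\epsilon)$ after the first step, and the final value is*
$$v'\simeq g(v)+k(h,v).$$
*The polynomial $k$ has small coefficients, degree at most $D$ in $h$, and degree at most $2D+1$ in $v$.*

*For a call, $k$ depends only on $f$, the kind of call and $p$. For a control operation, it depends only on $f$, the place in the turn and the stored letter, and also on $j$ in the case of the probe.*

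*Proof.* Inspection of §4.3 shows that the $i$-th point of the unperturbed run is
$$c_i+F_i(v)+hb_i.\tag{5}$$
Here $F_i$ has degree at most 2. The vector $b_i$ and the coefficients of $F_i$ are at most a moderate multiple of $\eta$. By $(*)$, the objects $c_i,F_i,b_i$ have only the dependence allowed for $k$.

The derivative of any part of the run does not depend on $h$, since calls are affine and nonlinear free gates do not involve $x_3$. It has degree at most 1 in $v$. Its coefficients are tame: apart from moderate factors, they contain only the explicit powers of $\eta$ in §4.3.

Let $\Pi_i$ be the Taylor polynomial of degree $D=r-1$ of $f-\hat U$ at $(c_i,0)$. Its coefficients are $O(\epsilon)$. If $\|(X-c_i,z)\|\le\rho\le1$, Taylor's theorem and the chain rule give
$$\|(f-\hat U-\Pi_i)(X,z)\|=O(\epsilon\rho^r).$$
Indeed, the $l$-th derivative of the remainder is $O(\epsilon\rho^{r-l})$, and it is multiplied by $l$ derivatives of $(X,z)$. No derivative is lost.

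Here $\rho$ is a moderate multiple of $\eta$, so
$$f(X,z)=\hat U(X,z)+\Pi_i(X,0)+O(\epsilon\|z\|+\epsilon^3).\tag{6}$$
This gives the bound on $z$, and the last term is negligible. Apply Lemma 5 to $X$. The unperturbed run stays within $1/8$ of the cell centres, so the states agree. Substituting (5) into the sum of Lemma 5 gives $k$. ∎

**Lemma 7.** *At the start of the turn at $p$, there is a coordinate $w$, independent of $j$, given by*
$$\xi=\eta^2(w+\theta_p(w)),$$
*where $\theta_p$ is a polynomial of bounded degree with small coefficients. It has the following properties.*

*(i) If $w$ is moderate, the turns of a block for the basic gate $g$ act as*
$$w'\simeq\eta^{-1}g(\eta w).\tag{7}$$

*(ii) If $w=o_j+\eta\zeta$ with $\zeta$ moderate, a turn with letter $P$ acts as $\zeta'\simeq\zeta+\kappa_j(p,\zeta)$. Here $\kappa_j$ is a tagged error with small coefficients, the same for all such turns.*

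*Proof.* A map of the form identity plus a polynomial with small coefficients is invertible on balls of moderate radius, by the contraction principle. We use such changes of coordinates freely.

*Errors of calls.* Let $\gamma_p$ be the number $\gamma$ of Proposition 4(a) for the call $S$ at $p$. Put $\xi=\eta y+\gamma_pe_3$, and suppose that $y$ is moderate. Then $\|\xi\|^{D+1}$ is negligible, so only $D$-jets at $\xi=0$ matter.

Apply Lemmas 5 and 6 to a swap word or the link word. These words are fixed, so their reference orbits and derivative products are bounded. The sum in Lemma 5 splits into the terms of calls and the terms of control operations.

By Proposition 4(a), the calls contribute $\gamma_p(e_3-e_1)$ to a swap word. They contribute $(\gamma_{p'}-\gamma_p)e_3$ to the link word, where $p'$ is the successor of $p$. Both contributions disappear in the coordinate $y$.

Each control operation contributes a polynomial in the initial $\xi$ and in the current node. Replacing $\xi$ by $\eta y$ and truncating at degree $D$ in $y$ changes this polynomial negligibly. So the two words act as
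$$y'\simeq Sy+k(p,y),\qquad\qquad y'\simeq y+A_{a(p)}(p,y)+B_{a(p')}(p',y).$$
The polynomials $k,A_a,B_a$ depend on the node only as displayed and through its letter. The term $B$ collects the control operations performed at $p'$.

A free gate at scale $\eta^3$ commutes with translations along $e_3$. So it also acts as $y'\simeq g(y)+k(p,y)$, with a polynomial $k$ as in Lemma 6.

At the start of the turn at $p$, define $u$ by $y=u+B_{a(p)}(p,u)$. A whole turn whose letter is the gate $a$ then acts on moderate $u$ as
$$u'\simeq a(u)+\kappa_a(p,u).\tag{8}$$
The polynomial $\kappa_a$ has small coefficients and is the same at all nodes with letter $a$. Its degrees are at most $D$ in $p$ and at most $4D+2\le5D$ in $u$.

*Errors of control operations.* In the $i$-th block, (8) gives the tagged errors $\kappa_a(tq_i,u)$. Their coefficients are small because $q_i$ is moderate. At $t=0$ they do not depend on $i$. So Proposition 4(b) gives one field $\phi$ for all blocks.

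Define $w$ by $u=\eta w+\phi(\eta w)$. For moderate $w$, Lemma 5 shows that the block acts as $u'\simeq g(u)+\delta_g\phi(u)$. This is (7).

For (ii), combine Lemma 6 for the probe with the formula for the link word. The variable $v$ of the probe differs from $\zeta$ by a small quantity. Up to small quantities, $\xi$ and $y$ are affine functions of $\zeta$. These differences have a negligible effect on the arguments of the error polynomials. ∎

## 6. Self-simulation

A word in basic gates is *short* if it is built from letters by $(\log N)^{O(1)}$ concatenations. It *implements* a map $F$ on a moderate input $w$ if running its letters according to (7) keeps the variable moderate and gives $w'\simeq F(w)$.

**Lemma 8.** *For each state $j$, let $W_j$ be a composition of gates that does not depend on $N$. There is a single short word that implements $W_j$, for every $j$, on all moderate inputs satisfying $|w_0-j|\le\frac13$ and $W_j(w)_0\in[\frac12,A]$ pointwise. Here $A$ is any fixed constant.*

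*Proof.* Each step uses Lemma 5 with $k_i=0$.

*Step 1: unit gates.* Scalings by $\eta^{\pm1}$ are short words. Used as in §4.3, they remove the factor $\eta$ from the nonlinear maps (7). So we can implement every basic gate acting on $w$ itself. We can also implement $w_i\mathrel{\pm}=\frac12w_l$ and $w_i\mathrel{\pm}=\eta w_l$.

*Step 2: polynomials* [BC]. Let $\varphi(w_0)$ be computed from $1,\frac12,w_0$ by $O(\log N)$ additions, subtractions and multiplications. Assume that all intermediate polynomials are uniformly bounded on the interval considered. By Leibniz's rule, their derivatives of each fixed order are then moderate.

For distinct $i,l\in\{1,2,3\}$, let $H_{il}(\varphi)$ be the map $w_i\mathrel{+}=\varphi(w_0)w_l$. Sums correspond to concatenation, and products correspond to (1). So $H_{il}(\pm\varphi)$ is given by a short word.

Every segment of this word is a product of $O(\log N)$ maps of the same form, with intermediate polynomials as coefficients. Hence the reference orbit and the derivative products are moderate, and the word implements $H_{il}(\pm\varphi)$. For constant $\varphi$, the indices may include $0$. By (1), we can also implement $w_1\mathrel{+}=w_0\varphi(w_0)$.

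We use two approximations:

- the product $1/(1-u)=\prod_{i\ge0}(1+u^{2^i})$, for $|u|<1$;
- the iterates of $u\mapsto(3u-u^3)/2$, which converge to $\operatorname{sgn}u$ on $[-1,1]\setminus\{0\}$.

Both converge doubly exponentially on complex neighbourhoods of compact subsets. So $O(\log N)$ operations give $C^r$-accuracy $\epsilon^2$. In this way we approximate any fixed rational number, the function $1/w_0$ on a compact interval of positive numbers, and the nearest integer to $w_0$ on a bounded set away from the half-integers.

Using (1) once more, we can thus implement:

- any fixed special gate, and hence any fixed word from Lemma 1;
- the map $w_1\mathrel{+}=j$ where $|w_0-j|\le0.4$, simultaneously for all states $j$;
- the map $w_1\mathrel{-}=1$ where $\frac14\le w_0\le A+1$.

*Step 3: conditional gates.* Consider inputs $w=je_1+\eta v$ with $v$ moderate. We claim that any fixed gate can be applied to $v$ for one chosen state $j$, while $v$ is left unchanged for the other states.

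Let $g$ be an invertible gate fixing $0$. Lemma 1 gives a word with the $(D+1)$-jet $je_1+x\mapsto je_1+g(x)$ at the chosen point and the identity jet at the others.

The same holds for a fold of $x_i$. First use Lemma 1 to translate the chosen point into $\{x_i=0\}$ and the others into $\{x_i=1\}$, keeping them distinct and nonzero. Apply the fold. Then use Lemma 1 to move the points back and to undo the invertible jets at the other points.

Up to a negligible term, these words act on $v$ as $\eta^{-1}g(\eta v)$. Conditional scalings, repeated $N$ times, remove the factor $\eta$ as in Step 1.

For translations, (1) implements $w_2\mathrel{+}=\eta\varphi(w_1)$ for any fixed rational polynomial with $\varphi(0)=0$. Choose $\varphi$ equal to $c$ at the chosen state and to $0$ at the others, to order $D+1$. Conditional transpositions give the other directions. This proves the claim.

*Step 4.* Multiply $w_1$ by $\eta$, add $j$ to it, and multiply the other coordinates by $\eta$. The result is $je_1+\eta w$. Step 3, applied for each state in turn, gives $je_1+\eta W_j(w)$.

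By Lemma 1, send all the points $je_1$ to $e_1$ with the jets of translations. Divide coordinates $0,2,3$ by $\eta$. Subtract $1$ from coordinate $1$ by Step 2, and divide it by $\eta$. The result is $W_j(w)$. ∎

### The choice of input

Let $\mu$ be a fixed negative power of two, so small that $\mu$ times the orbit of $0$ under the probe word stays within $1/8$ of $0$. We choose $\mathbf u_0,\dots,\mathbf u_n$ so that a cycle through all nodes does the following to $w\in Q_j$.

1. Contract by $\eta$ about $je_0$, and write the result as $je_0+\mu\zeta$.
2. Run the probe word on $\zeta$. For each letter $P$, map $je_0+\mu\zeta$ to $o_j+\eta\zeta$, perform the turn $P$, and map back.
3. Expand by $\eta^{-1}$ about $je_0$.
4. Apply $U$.

Apart from the turns $P$, each of these maps is covered by Lemma 8 or involves $O(N)$ repetitions of a scaling covered by it. So the $\mathbf u_i$ are short and independent of $j$, and $|I|=(\log N)^{O(1)}$. There is no circularity, because $U$ was fixed before its input.

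At the start of item 2, $\|\zeta\|=O(\eta)$. By Lemma 7(ii), Proposition 4(c) and Lemma 5, that item acts as $\zeta'\simeq\zeta$. Hence the whole cycle acts as
$$w'\simeq U(w).\tag{9}$$

Let $\sigma(j)$ be the sequence of states of this cycle, and let $\omega$ be that of the start routine. Neither depends on $f$. Put
$$\Omega=\{|X-X^*|<\eta\}\times(-1,1)^{m-4}.$$
Fix a closed ball $B$ that contains $\hat Q\cup\hat U(\hat Q)$ in its interior.

**Proposition 9.** *Let $N$ be large. For each $f\in\mathcal F$ there are an embedding $\Psi_f:B\to\hat Q$ and a map $\mathcal Rf\in\mathcal F$ with the following properties.*

*(a) Points of $\Psi_f(\hat Q_j)$ follow the states $\sigma(j)$, and*
$$f^{|\sigma(j)|}\circ\Psi_f=\Psi_f\circ\mathcal Rf\quad\text{on }\hat Q_j.$$
*For $0\le i<|\sigma(j)|$, the map $f^i\circ\Psi_f$ is $\frac12$-Lipschitz on $\hat Q_j$.*

*(b) Points of $\Omega$ follow the states $\omega$, and $f^{|\omega|}(\Omega)\subset\Psi_f(\Omega)$.*

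*Proof.* Let $X(w)$ be the point with coordinate $w$ at the start of the turn at $p_0$.

The last step of the cycle belongs to a call. It is affine, invertible and the same for all $j$. Before this step, $\|z\|=O(\epsilon)$. So (6) shows that the final point $(X',z')$ satisfies
$$z'=\Theta(X')+O(\epsilon^2).$$
Here $\Theta$ is the $z$-component of the last Taylor polynomial, composed with the inverse of that step. It has coefficients $O(\epsilon)$ and does not depend on $j$. Put
$$\Psi_f(w,z)=\bigl(X(w),\ \Theta(X(w))+\epsilon^{1/2}z\bigr).$$

The estimates of §5 apply to the family $\Psi_f|\hat Q_j$. Define $\mathcal Rf=\Psi_f^{-1}f^{|\sigma(j)|}\Psi_f$ on $\hat Q_j$. By (9), its first component differs negligibly from $U$. Its second component is $O(\epsilon^{3/2})$. Therefore
$$\|\mathcal Rf-\hat U\|_{C^r}\le\eta^{-C}\epsilon^{3/2}<\epsilon.$$
By (5) and Lemma 5, every intermediate point is constant up to a function whose norm is a moderate multiple of $\eta$. This gives the Lipschitz bound.

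The start routine is affine, has moderate length and has tame derivative products. So the $f$-orbit of a point of $\Omega$ stays within a small distance of its $\hat U$-orbit. The initial data is at most a moderate multiple of $\eta$. By (4), the endpoint has $w=X^*+o(\eta)$ and $z=O(\epsilon)$. It therefore lies in $\Psi_f(\Omega)$. ∎

## 7. Proofs of the theorems

Let $T$ bound the number of unmarked letters in $\omega$ and in each $\sigma(j)$. Then $T\le2^{O(|I|)}$.

During the cycle for $j$, each probe reads the digit $\chi(j)+1$. So $\sigma(j)$ has no marked letter if $\chi(j)=0$. Otherwise it has exactly $T'$ marked letters, all with mark $\chi(j)$, where $T'\ge2^{|I|^2}$ does not depend on $j$. Fix $N$ so large that Proposition 9 holds and $T'\ge100T$.

Let $f\in\mathcal F$. Then all $\mathcal R^kf$ are defined and lie in $\mathcal F$.

**Historic behaviour.** Extend $\sigma$ to words by concatenation. By Proposition 9 and induction, every point of $\Omega$ has the itinerary
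$$\omega\ \sigma(\omega)\ \sigma^2(\omega)\cdots.$$

If $j$ is unmarked, then $\sigma^k(j)$ is unmarked and has length at most $T^k$. If $j$ is marked, the marks in $\sigma^k(j)$ sum to $\chi(j)T'^k$, and
$$|\sigma^k(j)|\le\sum_{i=0}^kT^iT'^{k-i}\le1.02\,T'^k.$$
For large $k$, the part of the itinerary before $\sigma^k(\omega)$ therefore has length at most
$$\sum_{i<k}\bigl(4.08\,T'^i+T^{i+1}\bigr)\le0.05\,T'^k.$$

The word $\omega$ begins with the marks $+1,-1,-1,-1$. At the end of the $\sigma^k$-image of its first letter, the average of the marks is at least $0.95/1.07>0.8$. At the end of the image of its fourth letter, the average is at most $-1.95/4.13<-0.4$. Any continuous $H$ equal to $\chi(j)$ near each $\hat Q_j$ gives statement 1.

**Wandering.** Suppose $f^n(\Omega)$ meets $\Omega$ for some $n\ge1$. Then the common itinerary is periodic, which contradicts statement 1. For a diffeomorphism, the iterates of $\Omega$ are therefore pairwise disjoint.

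During the stretch $\sigma^k(\omega)$, the iterate of $\Omega$ lies in the image of a cell under a composition of $k$ of the $\frac12$-Lipschitz maps of Proposition 9. Its diameter is $O(2^{-k})$. This gives statement 2.

**Sinks.** Each $\mathcal R^kf$ has a fixed point in the interior of $\hat Q_{j_*}$ at which its derivative has spectral radius in $[\frac14,\frac34]$. This gives a fixed point of $f^{n_k}$ with the same eigenvalues, where $n_k=|\sigma^k(j_*)|\ge2^k$. It is a hyperbolic periodic sink of $f$.

Along any one sink, the spectral radius of $Df^n$ tends to $0$ as $n$ runs through multiples of the period. So each sink arises for only finitely many $k$. This gives statement 3.

**Diffeomorphisms.** It remains to find a diffeomorphism whose restriction lies in $\mathcal F$. Let $\tau>0$ be sufficiently small. On $\hat Q_j$, write $X=je_0+Z$ and put
$$f_0(X,z)=\begin{cases}\bigl(U(X),\ \tau(3j\pm z_1),\ \tau z_2,\dots\bigr)&\text{if $g_j$ is invertible},\\[2pt] \bigl(U(X)+\tau z_1e_i,\ \tau(3j\pm Z_i),\ \tau z_2,\dots\bigr)&\text{if $g_j$ is the fold of $Z_i$}.\end{cases}$$
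Then $f_0\in\mathcal F$. Each formula defines an automorphism of $\mathbb R^m$, and we choose the sign so that it preserves orientation. The coordinate $z_1$ separates the images of different cells.

By the disc theorem [H, Ch. 8], an orientation-preserving embedding of finitely many disjoint closed discs into $\mathbb R^m$ is induced by a compactly supported isotopy. Apply this to discs slightly larger than the cells, and place the result in a chart of $M$. We obtain a $C^\infty$ diffeomorphism extending $f_0$. The diffeomorphisms whose restriction to $\hat Q$ lies in $\mathcal F$ form the required open set $\mathcal U$. This proves Theorem A. ∎

**Flows.** Let the manifold have dimension $m+1\ge6$. Embed in it a solid torus $\mathbb D^m\times\mathbb R/\mathbb Z$, where the disc contains $\hat Q$ and the support of the isotopy. Suspend the isotopy, taking it stationary for $\theta\in[0,\frac12]$, and extend the vector field to the manifold.

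For every sufficiently $C^r$-close field, the return map to $\{\theta=0\}$, restricted to $\hat Q$, lies in $\mathcal F$. Its sinks give infinitely many attracting periodic orbits.

Use the observable $H(x)b(\theta)$, where $H$ is supported inside the disc, and $b$ is supported in $(0,\frac12)$ and has integral $1$. For sufficiently close fields, the return time from $\hat Q_j$ is within $0.01$ of $1$, and the integral of the observable during that return is within $0.01$ of $\chi(j)$. So the time averages have upper limit at least $\frac12$ and lower limit at most $-\frac14$ on the flow saturation of $\Omega$, which is open. This proves Theorem B. ∎
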